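# Consistent convex bicombings: a solution of the Descombes–Lang problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Descombes and Lang asked whether a metric space with a conical geodesic bicombing has a convex one, and whether a space with a convex bicombing has a consistent convex one. We prove that both answers are yes for all proper spaces, equivariantly, and for all injective spaces, proper or not. Both answers are no for general complete spaces, even bounded separable ones. A known lemma is reproved by adapting the monotone descent onto tropical convex hulls used by Comăneci for location problems.

## 1. Introduction

A *segment* in a metric space $X$ is a constant-speed geodesic $[0,1]\to X$. A *bicombing* $\sigma$ selects a segment $\sigma_{xy}$ from $x$ to $y$ for all $x,y\in X$. It is

- *conical* if $d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)d(x,x')+t\,d(y,y')$;
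- *convex* if every function $t\mapsto d(\sigma_{xy}(t),\sigma_{x'y'}(t))$ is convex;
- *consistent* if subsegments of selected segments, reparametrized, are selected;
- *reversible* if $\sigma_{xy}(t)=\sigma_{yx}(1-t)$.

A segment $c$ is *straight* if $d(c(\cdot),z)$ is convex for every $z\in X$. The segments of a convex bicombing are straight.

A space is *injective*, equivalently *hyperconvex*, if any family of closed balls $B(x_j,\rho_j)$ with $d(x_j,x_k)\le\rho_j+\rho_k$ has a common point. Injective spaces are complete. Each has a conical bicombing equivariant under all isometries [L, Proposition 3.8].

Descombes and Lang [DL1] introduced the following hierarchy of nonpositive curvature conditions, where the last three ask for the existence of a bicombing:

$$\text{CAT(0)}\Rightarrow\text{Busemann}\Rightarrow\text{consistent convex}\Rightarrow\text{convex}\Rightarrow\text{conical}.$$

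They asked whether the last two arrows can be reversed. The problem is restated in [DL2, §1], for proper spaces in [BM, Question 1.2] and [B, §1.2], and for complete spaces in [BKS, Question 7.1].

### Previous results

To my knowledge, the strongest general results were these.

1. A proper space with a conical bicombing has a convex bicombing [DL1, Theorem 1.1].
2. If bounded subsets have finite combinatorial dimension, a convex bicombing is consistent, reversible and unique [DL1, Theorem 1.2].
3. A proper space with a conical bicombing has a consistent bicombing by straight segments, for which the convexity condition holds when $d(x,y)=d(x',y')$ [B, Theorem 1.4]. That bicombing is not known to be conical.

No space was known to have a conical bicombing but no consistent convex one.

### New results

**Theorem A.** Every injective metric space has a reversible consistent convex bicombing.

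A set is *$\sigma$-convex* if it contains $\sigma_{xy}$ whenever it contains $x$ and $y$. Write $C(A)$ for the smallest closed $\sigma$-convex set containing $A$.

**Theorem B.** Let $X$ be a proper metric space with a conical bicombing $\sigma$. Then $X$ has a reversible consistent convex bicombing $\tau$ that is equivariant under every isometry under which $\sigma$ is equivariant. Moreover, $\tau_{xy}$ lies in $C(\{x,y\})$.

More generally, this holds if $X$ is complete and $C(A)$ is compact for every finite $A$.

**Theorem C.** There are bounded, complete, separable metric spaces $X_1$ and $X_2$ such that:

1. $X_1$ has a conical bicombing, but some two of its points are joined by no straight segment. In particular, $X_1$ has no convex bicombing.
2. $X_2$ has a convex bicombing but no consistent convex bicombing.

Section 6 gives consequences for injective hulls, flat tori and the Farrell–Jones conjecture.

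### Method

Comăneci [C] shows that a location problem with order-monotone dissimilarities has an optimum in the tropical convex hull of the data. He lowers slack coordinates one at a time. No dissimilarity increases, and tight coordinates stay tight.

For Theorem A we express convexity as a system of upper bounds on distances and satisfy them all by a known lemma (Lemma 3), which we reprove by this descent. For Theorem C we use its endpoint, the tropical projection [CGQ], to build the bicombings. In Theorem B no order is available. We instead use a barycenter map that, like the tropical projection, has star-shaped fibres.

Retractions with such fibres are the *sunny* retractions of Bruck and Reich. Discrete harmonic curves occur in [DL1, B], and fixed points on spaces of bicombings occur in [B]. We also use Perron envelopes and the doubling of variables from viscosity theory. The two competing geodesics behind Theorem C come from [DL1, Examples 3.4 and 3.5].

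## 2. Coherent families

Following [DL2], call a family of segments *coherent* if $(s,t)\mapsto d(c(s),c'(t))$ is convex on $[0,1]^2$ for all members $c,c'$. This is automatic when $c=c'$. A segment is straight exactly when it is coherent with every constant segment.

**Lemma 1.** A coherent family joining every ordered pair of points is a reversible consistent convex bicombing.

*Proof.* Let $c,c'$ be members, and let $a,b:[0,1]\to[0,1]$ be affine. If $c\circ a$ and $c'\circ b$ have the same endpoints, their distance is a nonnegative convex function vanishing at $0$ and $1$. Hence they coincide. This gives uniqueness, consistency and reversibility. Convexity follows by setting $s=t$. ∎

Conversely, if $\tau$ is consistent and convex, then

$$s\mapsto d\big(\tau_{xy}(a(s)),\tau_{x'y'}(b(s))\big)\quad\text{is convex}\tag{1}$$

for all nondecreasing affine maps $a,b$ from an interval to $[0,1]$. If $\tau$ is also reversible, its segments are therefore coherent.

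**Lemma 2.** Let $\{0,1\}\subset S\subset[0,1]$ and $u:S\to X$. If $d(u(\cdot),z)$ is convex on $S$ for every $z$, then $u$ is $L$-Lipschitz, where $L=d(u(0),u(1))$. In particular, if $S=[0,1]$, then $u$ is a segment.

*Proof.* For $s<t$, use $z=u(t)$ and then $z=u(0)$:
$$d(u(s),u(t))\le(1-s/t)\,d(u(0),u(t))\le(t-s)L.$$
An $L$-Lipschitz curve on $[0,1]$ whose endpoints are at distance $L$ is a segment. ∎

We will use the weight $w(t)=5-t^2$, which lies between $1$ and $5$ on $[-1,2]$. If $\xi$ is a symmetric random variable with $|\xi|\le1$, then

$$\mathbb E\,w(t+\xi)=w(t)-\mathbb E\xi^2\le\big(1-\tfrac15\mathbb E\xi^2\big)w(t)\qquad(0\le t\le1).\tag{2}$$

## 3. Injective spaces

Let $X$ be injective. Write $d_x=d(x,\cdot)$ and
$$\Delta=\{f:X\to\mathbb R:\ f(z)+f(z')\ge d(z,z')\text{ for all }z,z'\}.$$

The next lemma is known; see [L, Proposition 3.1], which follows Dress. We prove it by the coordinate descent of [C].

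**Lemma 3.** There is a map $p:\Delta\to X$ such that $d_{p(f)}\le f$ and $d(p(f),p(f'))\le\sup|f-f'|$.

*Proof.* Well-order $X$, and lower each coordinate in turn to its least feasible value:
$$g(z)=\max\Big\{0,\ \sup_{v<z}\big(d(z,v)-g(v)\big),\ \sup_{v>z}\big(d(z,v)-f(v)\big)\Big\}.$$
For $v<z$, the formula for $g(v)$ gives $g(v)\ge d(z,v)-f(z)$. Hence $g\le f$. By construction, $g\in\Delta$.

If $g'\in\Delta$ and $g'\le g$, then
$$g'(z)\ge\max\{0,\sup_{v\ne z}(d(z,v)-g'(v))\}\ge g(z).$$
Thus $g$ is minimal in $\Delta$. Hyperconvexity gives a point $p(f)$ with $d_{p(f)}\le g$, and minimality gives equality. By transfinite induction, replacing $f$ by $f'$ changes each $g(z)$ by at most $\sup|f-f'|$. ∎

We also use **Baillon's theorem** [Bai]: in a bounded metric space, a decreasing sequence of nonempty hyperconvex subsets has nonempty intersection.

**Proposition 4.** Let $\mathcal C$ be a coherent family in $X$ containing all constant segments, and let $x,y\in X$. There is a segment $u$ from $x$ to $y$ such that $\mathcal C\cup\{u\}$ is coherent.

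*Proof.* For $a,b,z\in X$, define
$$r_{a,b}(z)=\inf\Big\{\tfrac12d(a,c(t_-))+\tfrac12d(b,c(t_+)):\ c\in\mathcal C,\ t_\pm\in[0,1],\ c\big(\tfrac{t_-+t_+}2\big)=z\Big\}.$$
Constant segments give $r_{a,b}\le\frac12(d_a+d_b)$. If $(c,t_\pm)$ represents $z$ and $(c',t'_\pm)$ represents $z'$, coherence gives
$$d(z,z')\le\tfrac12d(c(t_-),c'(t'_-))+\tfrac12d(c(t_+),c'(t'_+)).$$
The triangle inequality through $a$ and $b$ now shows that $r_{a,b}\in\Delta$. Also,
$$\sup|r_{a,b}-r_{a',b'}|\le\tfrac12d(a,a')+\tfrac12d(b,b').\tag{3}$$

Put $L=d(x,y)$, $S_n=2^{-n}\mathbb Z\cap[0,1]$ and $S=\bigcup_nS_n$. Let $M$ be the set of maps $u:S\to B(x,L)$ with $u(0)=x$ and $u(1)=y$. With the supremum metric, $M$ is bounded and complete.

Let $H_n$ consist of those $u\in M$ for which
$$s\mapsto d(u(s),c(\ell(s)))\quad\text{is convex on }S_n\cap\ell^{-1}[0,1]$$
for every $c\in\mathcal C$ and every affine $\ell:\mathbb R\to\mathbb R$. Clearly $H_{n+1}\subset H_n$. Convexity on a grid can be checked on consecutive triples. So, with $h=2^{-n}$, membership in $H_n$ is equivalent to
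$$d_{u(s)}\le r_{u(s-h),u(s+h)}\qquad\text{for all }s\in S_n\cap(0,1).\tag{4}$$

*We claim that $H_n$ is nonempty and hyperconvex.* Take a possibly empty family $u^j\in H_n$ with radii $\rho_j\ge0$ satisfying $d(u^j,u^k)\le\rho_j+\rho_k$. Let $A=M\cap\bigcap_jB(u^j,\rho_j)$. We must show that $A$ meets $H_n$.

For $s\in S\cap(0,1)$, put
$$a_s=\min\Big\{d_x+L,\ \inf_j\big(d_{u^j(s)}+\rho_j\big)\Big\}.$$
The triangle inequality gives $a_s\in\Delta$. A map with the correct endpoints belongs to $A$ if $d_{u(s)}\le a_s$ for all such $s$. Taking $u(s)=p(a_s)$ shows that $A\ne\emptyset$.

Let $u\in A$, $s\in S_n\cap(0,1)$ and $r=r_{u(s-h),u(s+h)}$. By (3), and by (4) for $u^j$, we have $r\ge d_{u^j(s)}-\rho_j$. Since $r\in\Delta$ and $r(x)\le L$, we also have $r\ge d_x-L$. Therefore $r(z)+a_s(z')\ge d(z,z')$ for all $z,z'$, and so $\min(r,a_s)\in\Delta$.

We can thus define $T:A\to A$ by keeping the endpoints and setting
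$$Tu(s)=\begin{cases}p\big(\min(r_{u(s-h),u(s+h)},a_s)\big),&s\in S_n\cap(0,1),\\ p(a_s),&s\in S\setminus S_n.\end{cases}$$
By Lemma 3, (3), and (2) with $\xi=\pm h$, the map $T$ is a strict contraction for the complete metric $\sup_sd(u(s),v(s))/w(s)$. Its fixed point satisfies (4). This proves the claim.

Baillon's theorem gives $u\in\bigcap_nH_n$. Since $\mathcal C$ contains the constants, Lemma 2 shows that $u$ extends to a segment. For $c\in\mathcal C$, the continuous function $d(u(s),c(t))$ satisfies the midpoint inequality for any two points with distinct dyadic first coordinates. Such pairs are dense, so the function is convex. ∎

*Proof of Theorem A.* By Zorn's lemma, there is a maximal coherent family containing the constants. By Proposition 4 it joins every ordered pair of points. Apply Lemma 1. ∎

The same argument proves a stronger statement.

**Theorem A′.** In an injective space, every coherent family of straight segments extends to a reversible consistent convex bicombing.

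## 4. Proper spaces

Balls are $\sigma$-convex for a conical bicombing $\sigma$. It therefore suffices to prove the general form of Theorem B. Assume that $X$ is complete and that $C(A)$ is compact for every finite $A$. Let $G$ be the group of isometries under which $\sigma$ is equivariant.

Let $P_1(X)$ be the space of Radon probability measures with finite first moment, with the Wasserstein metric $W_1$. We use the barycenter theorem of Es-Sahib–Heinich, Navas and Descombes, in the form given in [B, §2.2]:

> There is a 1-Lipschitz map $b:P_1(X)\to X$ with $b(\mu)\in C(\operatorname{spt}\mu)$.

In particular, $b(\delta_x)=x$. The construction uses only iterated applications of $\sigma$ and limits, so $b$ is $G$-equivariant; compare [DL2, Theorem 4.1(3)].

### 4.1 A barycenter map with star-shaped fibres

Let $P$ be the set of finitely supported probability measures on $X$, and write $C_\mu=C(\operatorname{spt}\mu)$. Let $\mathcal B$ be the set of $G$-equivariant 1-Lipschitz maps $\beta:P\to X$ with $\beta(\mu)\in C_\mu$. This is a nonempty closed subset of $\prod_\mu C_\mu$. Hence it is compact Hausdorff in the topology of pointwise convergence.

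**Proposition 5.** Some $\beta\in\mathcal B$ satisfies
$$\beta\big((1-\lambda)\delta_{\beta(\mu)}+\lambda\mu\big)=\beta(\mu)\qquad(\mu\in P,\ 0\le\lambda\le1).\tag{5}$$

*Proof.* We first show that every continuous $R:\mathcal B\to\mathcal B$ has a fixed point. For a Radon probability measure $m$ on $\mathcal B$, define
$$\Phi(m)(\mu)=b\big((\mathrm{ev}_\mu)_*m\big),\qquad\text{where }\mathrm{ev}_\mu(\beta)=\beta(\mu).$$
This point lies in $C_\mu$, and $\Phi(m)$ is equivariant. Moreover,
$$d\big(\Phi(m)(\mu),\Phi(m)(\nu)\big)\le\int d(\beta(\mu),\beta(\nu))\,dm(\beta)\le W_1(\mu,\nu).$$
So $\Phi(m)\in\mathcal B$, and $\Phi(\delta_\beta)=\beta$. The map $\Phi$ is weak* continuous, because $W_1$ metrizes weak* convergence of probability measures on the compact space $C_\mu$. By the Schauder–Tychonoff theorem, $m\mapsto\delta_{R\Phi(m)}$ has a fixed point $m$. Then $R$ fixes $\Phi(m)$.

For $0<\lambda\le1$, let $(R_\lambda\beta)(\mu)$ be the unique solution of
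$$x=\beta\big((1-\lambda)\delta_x+\lambda\mu\big).$$
The right side is a $(1-\lambda)$-contraction of $X$ preserving $C_\mu$, so the solution exists and lies in $C_\mu$. Uniqueness gives equivariance. The solutions $x,y$ for $\mu,\nu$ satisfy
$$d(x,y)\le(1-\lambda)d(x,y)+\lambda W_1(\mu,\nu).$$
Thus $R_\lambda\beta\in\mathcal B$.

To check continuity at $\beta$, put $x=(R_\lambda\beta)(\mu)$ and $\nu=(1-\lambda)\delta_x+\lambda\mu$. For $x'=(R_\lambda\beta')(\mu)$, the triangle inequality through $\beta'(\nu)$ gives
$$\lambda\,d(x,x')\le d(\beta(\nu),\beta'(\nu)).$$
So $R_\lambda$ is continuous. Substitution in the defining equation gives $R_\lambda R_\kappa=R_{\lambda\kappa}$.

Put $\lambda_k=2^{-2^{-k}}$. Since $\lambda_{k+1}^2=\lambda_k$, the nonempty compact sets $\operatorname{Fix}(R_{\lambda_k})$ decrease. Any $\beta$ in their intersection satisfies (5) for all $\lambda=\lambda_k^j$. These values are dense in $[0,1]$, so (5) follows by continuity. ∎

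Fix such a $\beta$. For a random point $Y$ with finitely many values, let $\beta[Y]$ denote the barycenter of its law. For jointly distributed $Y,Y'$,
$$d(\beta[Y],\beta[Y'])\le\mathbb E\,d(Y,Y').\tag{6}$$

### 4.2 Harmonic curves with many step sizes

We use random steps whose variance is spread equally over an almost scale-invariant set. This will let us compare curves traversed at different speeds.

Let $p_1,p_2,\dots$ be the primes, and put
$$F_N=\{N^{-1}p_1^{-e_1}\cdots p_N^{-e_N}:\ e_i\in\{0,\dots,N-1\}\}\subset(0,1/N].$$
If $q=\prod_ip_i^{k_i}$ is a positive rational, then for large $N$,
$$\frac{|F_N\cap qF_N|}{|F_N|}=\prod_i\Big(1-\frac{|k_i|}N\Big)\longrightarrow1.\tag{7}$$
Let $\xi_N$ take each value $\pm h$, for $h\in F_N$, with probability proportional to $h^{-2}$.

Fix $x,y\in X$ and put $L=d(x,y)$. There is a unique map $u_N:\mathbb R\to C(\{x,y\})$ that equals $x$ on $(-\infty,0]$, equals $y$ on $[1,\infty)$, and satisfies
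$$u_N(t)=\beta[u_N(t+\xi_N)]\qquad(0<t<1).\tag{8}$$
Indeed, by (2) and (6), the right side defines a strict contraction for the metric $\sup_{0<t<1}d(u(t),v(t))/w(t)$.

**Lemma 6.** For all $s,t$, we have $d(u_N(s),u_N(t))\le(|s-t|+1/N)L$.

*Proof.* Put $\varepsilon=1/N$. We use the following maximum principle. Suppose $\varphi$ is bounded on $U\subset(0,1)$ and satisfies $\varphi(t)\le\mathbb E\varphi(t+\xi_N)$ there. Suppose also that $\varphi\le0$ at all points outside $U$ within distance $\varepsilon$ of $U$. Then $\varphi\le0$ on $U$. Indeed, by (2), the number $m=\sup_U\max(\varphi,0)/w$ satisfies $m\le(1-\frac15\mathbb E\xi_N^2)m$.

By (6) and (8), this applies to $d(x,u_N(t))-(t+\varepsilon)L$ on $(0,1)$, and symmetrically at $y$. Thus, for all real $t$,
$$d(x,u_N(t))\le(\max(t,0)+\varepsilon)L,\qquad d(y,u_N(t))\le(\max(1-t,0)+\varepsilon)L.$$
For $r>0$, put $\varphi(t)=d(u_N(t),u_N(t+r))-(r+\varepsilon)L$. The preceding bounds give $\varphi\le0$ when $t\le0$ or $t\ge1-r$. On $(0,1-r)$, the maximum principle applies by (6) and (8). ∎

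Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$, the same for all pairs $x,y$. Define
$$\tau_{xy}(t)=\lim_\omega u_N(t)\in C(\{x,y\}).$$
The limit exists by compactness. By Lemma 6, $\tau_{xy}$ is a segment and the convergence is uniform along $\omega$. Uniqueness in (8) shows that $\tau$ is $G$-equivariant. By Lemma 1, it remains to prove coherence.

### 4.3 Coherence

Let $u_N,u'_N$ be the curves for $(x,y)$ and $(x',y')$. Put
$$D_N(s,t)=d(u_N(s),u'_N(t)),\qquad D(s,t)=d(\tau_{xy}(s),\tau_{x'y'}(t)).$$

Fix a rational $q\ne0$, and write $F=F_N$ and $F'=|q|^{-1}F_N$. For $h\in F\cup F'$, define
$$v_h=\begin{cases}(h,qh),&h\in F\cap F',\\(h,0),&h\in F\setminus F',\\(0,qh),&h\in F'\setminus F.\end{cases}$$
Let $\zeta_N$ take each value $\pm v_h$ with probability proportional to $h^{-2}$.

Each coordinate $\zeta_N^{(i)}$, conditioned on being nonzero, has the law of $\xi_N$. By (5), the additional mass at zero does not change the barycenter in (8). So, for $s,t\in(0,1)$,
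$$u_N(s)=\beta[u_N(s+\zeta_N^{(1)})],\qquad u'_N(t)=\beta[u'_N(t+\zeta_N^{(2)})].$$
By (6),
$$D_N(z)\le\mathbb E\,D_N(z+\zeta_N)\qquad(z\in(0,1)^2).\tag{9}$$

For a quadratic form $Q$, the expectation $\mathbb E\,Q(\zeta_N)$ is a positive multiple of
$$|F\cap F'|\,Q(1,q)+|F\setminus F'|\,Q(1,0)+|F'\setminus F|\,Q(0,q).$$
Hence (7) gives
$$Q(1,q)<0\quad\Longrightarrow\quad\mathbb E\,Q(\zeta_N)<0\text{ for all large }N.\tag{10}$$

Suppose that $D$ is not convex. By continuity, its midpoint inequality fails for some pair $z_0\pm a_0(1,q)$ in the open square, with $a_0>0$ and $q\ne0$ rational.

Use coordinates $z=z_0+a(1,q)+r(0,1)$. Let $\ell(a)$ be the affine function agreeing with $D$ at the two chosen points. Then $\eta=D(z_0)-\ell(0)>0$. Choose $r_0>0$ so small that
$$\Pi=\{|a|\le a_0,\ |r|\le r_0\}$$
lies in the open square and $D-\ell\le\eta/4$ on the sides $a=\pm a_0$. For large $K$, the polynomial
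$$\psi=\ell(a)-\frac{\eta a^2}{4a_0^2}+Kr^2$$
satisfies $D-\psi\le\eta/2$ on $\partial\Pi$, while $(D-\psi)(z_0)=\eta$. Its quadratic part $Q$, in the original coordinates, has $Q(1,q)<0$.

The set $E=\{z\in\Pi:(D-\psi)(z)\ge3\eta/4\}$ has positive distance from $\partial\Pi$. Choose $N$ such that $|D_N-D|\le\eta/8$ on $\Pi$, all values of $\zeta_N$ are shorter than that distance, and $\mathbb E\,Q(\zeta_N)<0$.

The finitely many rational vectors $v_h$ generate a discrete subgroup $\Gamma\subset\mathbb R^2$. Let $z$ maximize $D_N-\psi$ on the finite set $\Pi\cap(z_0+\Gamma)$. Comparison with $z_0$ shows that $z\in E$. Thus every value of $z+\zeta_N$ belongs to the same finite set. By maximality, (9), and the symmetry of $\zeta_N$,
$$(D_N-\psi)(z)\ge\mathbb E\,(D_N-\psi)(z+\zeta_N)\ge(D_N-\psi)(z)-\mathbb E\,Q(\zeta_N).$$
This contradicts $\mathbb E\,Q(\zeta_N)<0$. Therefore $D$ is convex, and Theorem B is proved. ∎

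## 5. The counterexamples

### 5.1 A common construction

Put $h_a(z)=\max(z-a,0)$. Let $Z$ be the set of convex, nondecreasing, 1-Lipschitz functions $f:\mathbb R\to\mathbb R$ with $f-h_0$ bounded. Give it the supremum metric. It is complete and separable, since $Z-h_0$ is a closed subset of the space of continuous functions on $[-\infty,\infty]$.

We have $\|h_a-h_{a'}\|=|a-a'|$, and for $f\in Z$,
$$\sup(f-h_a)=f(a).\tag{11}$$
Consequently,
$$\|f-h_a\|\le3\quad\Longrightarrow\quad\|f-(h_a-6)\|=6+f(a)\ge3.\tag{12}$$
For $0\le\lambda\le1$, put
$$g_\lambda=(1-\lambda)h_0+\lambda h_1,\qquad\text{so that}\qquad g_\lambda(z)=\max\{0,(1-\lambda)z,z-\lambda\}.$$
Then $\|g_\lambda-g_\mu\|=|\lambda-\mu|$.

For each $n\ge1$, let $V_n$ be a Euclidean space, possibly zero. Give $Z\times V_n$ the maximum of the two metrics, and identify $f$ with $(f,0)$. Suppose that $Y_n\subset Z\times V_n$ are closed sets of uniformly bounded diameter containing $h_0$ and $h_1$. Suppose they have conical bicombings $\sigma^n$.

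Let $X$ be the set of sequences $(y_n)\in\prod_nY_n$ such that $d(y_n,g_\lambda)\to0$ for some $\lambda\in[0,1]$, with the supremum metric. The limit parameter $\lambda$ is a 1-Lipschitz function on $X$. It follows that $X$ is closed in the product, and hence bounded and complete. It is separable, since its elements can be approximated by sequences in $\prod_n(Z\times V_n)$ that eventually equal some $g_\lambda$.

In both examples we will check:

> (∗) If two sequences have limits $g_\lambda$ and $g_\mu$, then applying $\sigma^n$ entrywise at time $t$ gives a sequence with limit $g_{(1-t)\lambda+t\mu}$.

The $\sigma^n$ then define a conical bicombing on $X$. It is convex if every $\sigma^n$ is convex.

Let $\mathbf x,\mathbf y\in X$ be the constant sequences $h_0,h_1$. They are at distance $1$. Given a segment $\gamma$ from $\mathbf x$ to $\mathbf y$, let $f^n_s$ be the $Z$-component of the $n$th entry of $\gamma(s)$. Put
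$$\varphi_n(s)=f^n_s(s).$$

**Lemma 7.** For all large $n$, the function $\varphi_n$ is not convex.

*Proof.* We have $\varphi_n(0)=\varphi_n(1)=0$. The limit parameter of $\gamma(1/2)$ is within $1/2$ of both $0$ and $1$, so it equals $1/2$. Hence $\varphi_n(1/2)\to g_{1/2}(1/2)=1/4$. ∎

### 5.2 Proof of Theorem C(1)

Take $V_n=0$. Consider the tropical cone generated by the functions $z\mapsto jz/n$:
$$K_n=\Big\{z\mapsto\max_{0\le j\le n}(jz/n+m_j):\ m_j\in\mathbb R\Big\}\subset Z.$$
It contains each $h_a$ and is invariant under adding constants. The tropical projection
$$\pi_nf(z)=\max_j\big(jz/n+m_j(f)\big),\qquad m_j(f)=\inf_z\big(f(z)-jz/n\big),$$
is a 1-Lipschitz retraction of $Z$ onto $K_n$, with $\pi_nf\le f$. Thus
$$Y_n=K_n\cap B(h_0,7),\qquad\sigma^n_{fg}(t)=\pi_n\big((1-t)f+tg\big)$$
define a closed set with a conical bicombing.

Let $k=\lfloor n(1-\lambda)\rfloor$. The affine minorants $0$, $kz/n$ and $z-\lambda$ of $g_\lambda$ show that $\|\pi_ng_\lambda-g_\lambda\|\le1/n$. This gives (∗). Let $X_1$ be the resulting space.

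Suppose that $\gamma$ is a straight segment from $\mathbf x$ to $\mathbf y$. Fix $n$ and write $f_s=f_s^n$. For $a\in[0,1]$, replace the $n$th entry of $\mathbf x$ by $h_a-6$. Every entry of $\gamma(s)$ is within $1$ of $h_0$. So, by (12), the distance from this new point to $\gamma(s)$ is $6+f_s(a)$. Hence $s\mapsto f_s(a)$ is convex.

Fix $s_0\in(0,1)$. Since $f_{s_0}$ is piecewise affine, there are $a\in(s_0,1)$ and $\delta>0$ such that it is affine on $[s_0,a+\delta]$, say with slope $j/n$. Then $j$ is the unique maximizing index in
$$f_{s_0}(a)=\max_i\big(ia/n+m_i(f_{s_0})\big).$$
By continuity, $f_s(a)=ja/n+m_j(f_s)$ for $s$ near $s_0$. Therefore $s\mapsto m_j(f_s)$ is convex near $s_0$. Moreover,
$$\varphi_n(s)\ge js/n+m_j(f_s),\qquad\text{with equality at }s=s_0.$$
Thus the continuous function $\varphi_n$ has a local supporting line at every interior point.

Such a function is convex. Otherwise, after subtracting a chord, it would have a positive maximum on an interval at whose endpoints it vanishes. At the leftmost maximizer, the supporting line would be horizontal, forcing maximizers further to the left.

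So every $\varphi_n$ is convex, contradicting Lemma 7. ∎

### 5.3 A convex bicombing from a tropical cone of curves

**Lemma 8.** For every $\varepsilon>0$, there is a convex bicombing $\theta^\varepsilon$ on $Z$ such that:

(a) the curve $t\mapsto h_{a+qt}-6$ is a selected segment whenever $a\in\mathbb R$ and $|q|\le\varepsilon$;

(b) $\|\theta^\varepsilon_{g_\lambda g_\mu}(t)-g_{(1-t)\lambda+t\mu}\|\le\varepsilon/4$.

*Proof.* Let $\mathcal S$ be the set of maps $F:[0,1]\to Z$ such that $t\mapsto F_t(z+qt)$ is convex for all $z\in\mathbb R$ and $|q|\le\varepsilon$. This set contains the constant curves. It is closed under pointwise maxima and under adding affine functions of $t$.

Define $\theta^\varepsilon_{fg}$ as the pointwise supremum of all $F\in\mathcal S$ with $F_0\le f$ and $F_1\le g$. Taking $q=0$ shows that each competitor is at most $(1-t)f+tg$. With $L=\|f-g\|$, the curve $\max\{f-tL,\ g-(1-t)L\}$ is a competitor. Hence the supremum belongs to $\mathcal S$ and has endpoints $f,g$. It is constant if $f=g$.

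We need a gluing fact. Suppose $\phi$ is convex on $[0,1]$, and $\chi\ge\phi$ is convex on $[t_0,t_1]$ with equality at $t_0$ and $t_1$. Then replacing $\phi$ by $\chi$ on that interval preserves convexity. To see this, we find a global supporting line at each point of $(0,1)$. Outside $(t_0,t_1)$, use one for $\phi$. At $t\in(t_0,t_1)$, use a supporting line $\ell$ for $\chi$. The convex function $\phi-\ell$ is nonpositive at $t$ and nonnegative at $t_0,t_1$, so it is nonnegative outside $(t_0,t_1)$.

Now let $F,F'$ be two selected curves, and let $t_0<t_1$. Let $\ell$ be the affine function agreeing with $\|F_t-F'_t\|$ at $t_0$ and $t_1$. On $[t_0,t_1]$, replace $F'_t$ by $\max\{F'_t,F_t-\ell(t)\}$. By the gluing fact, the new curve belongs to $\mathcal S$. Its endpoints are unchanged. Maximality of $F'$ gives $F_t-F'_t\le\ell(t)$ on $[t_0,t_1]$.

Exchanging $F$ and $F'$ shows that $\|F_t-F'_t\|$ is convex. Taking $F'$ constant and applying Lemma 2 shows that $F$ is a segment. So $\theta^\varepsilon$ is a convex bicombing.

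For (a), the stated curve is jointly convex in $(t,z)$, so it lies in $\mathcal S$. Every competitor satisfies $F_t(a+qt)\le-6$. By (11), $F_t\le h_{a+qt}-6$.

For (b), put $\lambda_t=(1-t)\lambda+t\mu$. When $|q|\le\varepsilon$, each of the three functions whose maximum is $g_{\lambda_t}(z+qt)$ has second derivative at least $-2\varepsilon$ in $t$. Thus $g_{\lambda_t}-\varepsilon t(1-t)$ is a competitor, while $g_{\lambda_t}$ is an upper bound. ∎

### 5.4 Proof of Theorem C(2)

We add Euclidean coordinates that force certain segments. Take $V_n=\mathbb R^{n+1}\times\mathbb R^{n+1}$, with the coordinates of each factor indexed by $j=0,\dots,n$. Put $k_j(a)=h_{(j+a_j)/n}-6$ and
$$Y_n=\big\{(f,a,b):\ |a|\le1,\ |b|\le1,\ \|f-k_j(a)\|\le7(1-b_j)\text{ for all }j\big\}.$$
These sets are closed and uniformly bounded, and they contain every $g_\lambda$.

Use $\theta^{2/n}$ on $Z$ and linear segments on $V_n$. Their product is a convex bicombing on $Z\times V_n$. Consider a selected segment $(f_t,a_t,b_t)$ with endpoints in $Y_n$. By Lemma 8(a), each curve $k_j(a_t)$ is a $\theta^{2/n}$-segment. Hence $\|f_t-k_j(a_t)\|$ is convex, and the segment stays in $Y_n$.

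This defines a convex bicombing $\sigma^n$ on $Y_n$. Lemma 8(b) and conicality give (∗). The resulting space $X_2$ therefore has a convex bicombing.

Suppose that $\tau$ is a consistent convex bicombing on $X_2$. Put $\gamma=\tau_{\mathbf x\mathbf y}$. Fix $n$ and $j\in\{0,\dots,n\}$, and let $z(t)=(j+2t-1)/n$. The curve
$$c(t)=\big(h_{z(t)}-6,\ (2t-1)e_j,\ e_j\big),\qquad0\le t\le1,$$
lies in $Y_n$. Indeed, its $j$th constraint reads $0\le0$, and the others have left side at most $2$ and right side $7$.

Let $\mathbf x^0,\mathbf x^1$ be obtained from $\mathbf x$ by replacing the $n$th entry by $c(0),c(1)$. They are at distance $2$. Put $\tilde c=\tau_{\mathbf x^0\mathbf x^1}$.

The $V_n$-component of $\tilde c$ is a 2-Lipschitz curve between Euclidean points at distance $2$, so it is linear. The $j$th constraint then forces the $n$th entry of $\tilde c(t)$ to be $c(t)$. Every other entry is within $1$ of $h_0$, since $\tilde c(t)$ is within $1$ of an endpoint.

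Now compare $\tilde c(t)$ with $\gamma(s)$, which is within $1$ of $\mathbf x$. Their entries other than the $n$th are at distance at most $2$. Their $V_n$-components are at distance at most $1+\sqrt2<3$. Also $\|f_s^n-h_{z(t)}\|\le1+|z(t)|\le3$. By (12),
$$d(\gamma(s),\tilde c(t))=6+f^n_s(z(t)).$$

Set $t=(ns-j+1)/2$, so that $z(t)=s$. By (1), $\varphi_n$ is convex on
$$[0,1]\cap\big[(j-1)/n,(j+1)/n\big].$$
As $j$ varies, these intervals cover $[0,1]$, and consecutive ones overlap in intervals of positive length. Thus every $\varphi_n$ is convex, contradicting Lemma 7. ∎

## 6. Consequences

**Corollary 9.** Every reversible consistent convex bicombing on a metric space extends to one on its injective hull. In particular, this applies to the geodesics of any CAT(0) or Busemann space.

*Proof.* Its segments are coherent and straight. Straight segments remain straight in the injective hull [DL1, Lemma 3.1]. Apply Theorem A′. ∎

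**Corollary 10.** Every proper injective space has a reversible consistent convex bicombing equivariant under its full isometry group.

*Proof.* Apply Theorem B to the equivariant conical bicombing of [L, Proposition 3.8]. ∎

**Corollary 11.** Let a group $\Gamma$ act properly and cocompactly by isometries on a proper space $X$ with a $\Gamma$-equivariant conical bicombing.

1. Every free abelian subgroup of rank $n\ge1$ acts by translations on an isometrically embedded $n$-dimensional normed space in $X$.
2. If $X$ has finite covering dimension, then $\Gamma$ satisfies the $K$- and $L$-theoretic Farrell–Jones conjectures with finite wreath products.

*Proof.* For an equivariant reversible consistent convex bicombing, these statements are [DL2, Theorem 1.2] and the main theorem of [KR], respectively. Theorem B supplies such a bicombing. ∎

Theorem A makes no equivariance claim. I do not know whether Corollary 10 holds without properness.
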